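\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Core}{\mathcal{C}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tX}{\widetilde X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{The Kodaira dimension of a symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle \tableofcontents

\section{Introduction}

Hu, Li and Ruan \cite{HLR} proposed to classify closed symplectic manifolds up to the birational cobordisms of Guillemin and Sternberg \cite{GS}. Such a cobordism factors into symplectic blow-ups, blow-downs and deformations. We call two closed connected symplectic manifolds \emph{birational} if a chain of these operations leads from one to the other. By weak factorization \cite{AKMW}, birational projective manifolds are birational in this sense. The basic theorem of the subject, proved in \cite{HLR}, is that uniruledness is a birational property. Here $X$ is uniruled if it has a nonzero genus zero Gromov--Witten invariant, in a nonzero class, with a point among its insertions.

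Li and Ruan \cite{LR1} went on to study uniruled divisors. Those with a suitably non-negative normal bundle occur only in uniruled manifolds, and the negative ones are meant to be contracted. This raises two questions. Which invariants does a non-uniruled manifold keep when it is contracted? How much does the end result depend on the contractions chosen?

For projective manifolds the answers are the Kodaira dimension and the uniqueness properties of minimal models. In real dimension four, Seiberg--Witten theory gives symplectic answers; see \cite{Li}. In higher dimensions a symplectic manifold has no plurigenera to work with. It was suggested in \cite{LR2} to read a Kodaira dimension from the canonical class of a minimal model. This requires that a minimal model exist and that the answer not depend on it.

In this article we define a Kodaira dimension for all closed symplectic manifolds, without reference to a minimal model, and prove that it is a birational invariant. To state the result we need a substitute for nefness of the canonical class. Call $X$ \emph{minimal} if its genus zero Gromov--Witten invariants vanish in every class $\beta$ with $c_1(\beta)>0$. Examples are projective manifolds with nef canonical class, symplectic manifolds with $c_1=0$, and symplectically aspherical manifolds.

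\begin{theorem}\label{main1}
The genus zero Gromov--Witten theory of a closed connected symplectic manifold $X$ of dimension $2n$ determines a number
$$\kappa(X)\in\{-\infty,0,1,\dots,n\}$$
with the following properties.
\begin{itemize}
\item[(i)] $\kappa(X)=-\infty$ if and only if $X$ is uniruled.
\item[(ii)] If $X$ and $X'$ are birational, then $\kappa(X)=\kappa(X')$.
\item[(iii)] If $X$ is minimal, then $\kappa(X)$ is the largest $k$ for which $c_1(X)^k$ is nonzero in rational cohomology.
\end{itemize}
\end{theorem}

The theorem of \cite{HLR}, which we use, is the case $\kappa=-\infty$. The same argument gives an answer to the second question.

\begin{theorem}\label{main2}
Let $X$ and $X'$ be minimal and birational. Then they have the same Betti numbers, and $\int_Xc_1(X)^n=\int_{X'}c_1(X')^n$. Their even big quantum cohomology algebras become isomorphic over a common extension of their fields of coefficients.
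\end{theorem}

For projective minimal models the equality of Betti numbers is due to Batyrev \cite{Ba} and Wang \cite{Wa}. The invariant $\kappa$ agrees with the known Kodaira dimensions in the following cases.

\begin{cor}\label{four}
In real dimension four, $\kappa$ is the symplectic Kodaira dimension of \cite{Li}.
\end{cor}

\begin{cor}\label{projective}
Let $X$ be a projective manifold that is birational to a projective manifold $Y$ with $K_Y$ nef. Then $\kappa(X)$ is the numerical dimension of $K_Y$, and so it is the classical Kodaira dimension when $K_Y$ is semiample.

Among projective manifolds of any dimension that have such a smooth minimal model, the numerical dimension, the canonical volume and the property of being of general type are invariant under symplectic deformation equivalence. They are even symplectic birational invariants.
\end{cor}

The symplectic deformation invariance of the Kodaira dimension was recently studied for threefolds by Wu \cite{Wu}, who treats for instance point blow-ups of smooth minimal models. We do not identify $\kappa$ with the classical Kodaira dimension when the minimal model is singular. Thus the deformation invariance of the classical Kodaira dimension for \emph{all} projective manifolds is not proved here.

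The definition of $\kappa$ starts from a simple observation. If $X$ is not uniruled, the point class is annihilated by the quantum connection $D$ in the $z$-direction. We let $\kappa(X)$ be the number of times, up to $n$, that the point class can be divided by $D$ in formal Laurent series at $z=0$. For a minimal manifold this amounts to dividing it by $c_1$.

To compare $X$ with a blow-up $\tX$, we use a Hamiltonian $S^1$-manifold $W$ whose extremal fixed components are $X$ and $\tX$. A generic orbit sphere joins a point of $X$ to a point of $\tX$. When $X$ is not uniruled, this sphere contributes a copy of the equivariant quantum cohomology of $\PP^1$ to that of $W$. The two point classes then correspond to the two roots of an irreducible quadratic equation. Hence the parts of the quantum connections of $X$ and $\tX$ that contain them are Galois conjugate.

The space $W$, and the use of shift operators and quantum Riemann--Roch on it, are taken from Iritani's decomposition theorem for projective blow-ups \cite{I2}. The idea of extracting birational invariants from summands of the quantum connection is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. On the symplectic side, Cai \cite{Cai} has shown that the quartic threefold is symplectically irrational. Our way of moving a point insertion through a localization graph comes from \cite{LR1}. What we add is the invariant $\kappa$ and the conjugation argument, which does not need a full decomposition theorem.

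In section 2 we define the \emph{core} of a non-uniruled manifold, derive $\kappa$ from it, and compute it for minimal manifolds. Section 3 describes the equivariant theory of $W$. In section 4 we show that the core is a birational invariant and deduce both theorems. Section 5 contains the applications.

\section{The core of a non-uniruled manifold}

\subsection{Conventions}

Cohomology has complex coefficients, and $|a|$ is half the degree of $a$. Curve classes are taken modulo torsion in all generating series. We write $\pt$ for the Poincar\'e dual of a point.

We use the genus zero descendent invariants of closed symplectic manifolds, their equivariant versions for Hamiltonian torus actions, and the virtual localization formula \cite{HS}, \cite{Hi}, \cite{CL}. We also use the quantum Riemann--Roch theorem \cite{CG}; for the almost K\"ahler setting see \cite{Co}. From \cite{HLR} we need the following.

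\begin{theorem}\label{HLRthm}
Uniruledness is a birational property. If $X$ is not uniruled, then every genus zero descendent invariant in a nonzero class with an insertion $\pt\,\psi^k$ vanishes.
\end{theorem}

\subsection{The quantum connection}

Let $X$ be closed and connected of dimension $2n$. Choose a homogeneous basis $\{\phi_i\}$ of $\bigoplus_{p\ge2}H^{2p}(X)$ and put $\tau=\sum t^i\phi_i$. The quantum product is given by
$$(a*b,c)=\sum_{\beta,m}\frac{Q^\beta}{m!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,m+3,\beta}.$$
For fixed $\beta$ this is a polynomial in $t$, for dimension reasons.

Consider the monoid generated by the classes that carry a nonzero genus zero descendent invariant. By Gromov compactness it has finitely many elements of bounded area. Let $\Lambda_X=\C[t][[Q]]$ be the ring of formal sums over this monoid. Looking at the terms of least area shows that $\Lambda_X$ is a domain. We denote its fraction field by $\Bbbk_X$. All of this depends only on the deformation class of the symplectic form.

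Put $E=c_1(X)+\sum(1-|\phi_i|)t^i\phi_i$ and $\mu(a)=|a|a$. On $H^*(X)\otimes\Bbbk_X((z))$ define
\begin{equation}\label{D}
D_X=z\partial_z-z^{-1}E*{}+\mu-n.
\end{equation}

For $\alpha=\phi_i$ let $\partial_\alpha=\partial/\partial t^i$. For $\alpha\in H^2(X)$ let $\partial_\alpha Q^\beta=\alpha(\beta)Q^\beta$. Flatness of the quantum connection gives
\begin{equation}\label{flat}
\partial_\alpha(E*)=\alpha*{}+[\alpha*,\mu].
\end{equation}

\begin{lemma}\label{nilpotent}
Every even class of positive degree acts nilpotently, by quantum multiplication, on the generalized kernel of $E*$.
\end{lemma}

\begin{proof}
Pass to the algebraic closure of $\Bbbk_X$, to which the derivations $\partial_\alpha$ extend. Let $P$ be the projection of the even quantum algebra onto one of its local factors, and let $\chi$ be the character of that factor.

The operator $\partial_\alpha P$ is off-diagonal with respect to $P$, while $E*$ and $\alpha*$ commute with $P$. Taking traces on even cohomology and using (\ref{flat}), we get
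$$\partial_\alpha\operatorname{tr}(P\,E*)=\operatorname{tr}(P\,\partial_\alpha(E*))=\operatorname{tr}(P\,\alpha*).$$
Thus $\partial_\alpha\chi(E)=\chi(\alpha)$. If $\chi(E)=0$, then $\chi$ vanishes on all even classes of positive degree. The generalized kernel of $E*$ on $H^*(X)$ is the sum of the images of the idempotents with $\chi(E)=0$, and the lemma follows.
\end{proof}

\subsection{The core and the Kodaira dimension}

Let $K$ be a field containing $\C$, and let $L$ be a free $K[[z]]$-module of finite rank. We will meet three kinds of $\C$-linear operators $T:L\to L$. In the last two, $\partial$ is a derivation of $K$ and $\sigma=e^{-z\partial}$.
\begin{itemize}
\item $T(fv)=fTv+z^2(\partial_zf)v$.
\item $T(fv)=fTv-z(\partial f)v$.
\item $T=\Sh-1$, where $\Sh(fv)=\sigma(f)\Sh v$.
\end{itemize}
In each case $T$ induces the same $K$-linear map $T_0$ on all the quotients $z^rL/z^{r+1}L\cong L/zL$. Put
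$$L^T=\{v\in L: T^mv\to0\ \text{$z$-adically as } m\to\infty\}.$$

\begin{lemma}\label{fitting}
The subset $L^T$ is a direct summand of the module $L$, and its reduction modulo $z$ is the generalized kernel of $T_0$. Its formation commutes with extension of the field $K$, together with its derivation. It is contained in every $T$-stable direct summand whose reduction contains the generalized kernel of $T_0$.
\end{lemma}

\begin{proof}
By the Leibniz rules above, the vectors $v\in L[z^{-1}]$ with $T^mv\to0$ form a $K((z))$-subspace. So $L^T$ is a saturated submodule, hence a direct summand.

Induction on $r$ shows that, on $L/z^rL$, the kernel and the image of $T^m$ are complementary and independent of $m$ for large $m$. These decompositions are compatible as $r$ varies. Hence $L^T$ maps onto the generalized kernel of $T_0$. The last two assertions follow by comparing ranks.
\end{proof}

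\begin{definition}
A \emph{core datum} over $K$ is a tuple $(L,D,p,\A,\pi)$ of the following kind.
\begin{itemize}
\item $L$ is a free $\mathbb Z/2$-graded $K[[z]]$-module of finite rank.
\item $D:L\to z^{-1}L$ is even and satisfies $D(fv)=z(\partial_zf)v+fDv$.
\item $p\in L$ is a vector with $Dp=0$.
\item $\A$ is a subalgebra of $\operatorname{End}_K(L/zL)$, and $\pi\in\A$.
\end{itemize}
Two core data are \emph{equivalent} if they become isomorphic after embedding their fields, over $\C$, in a common field.
\end{definition}

This is an equivalence relation, since any two extensions of a field embed in a common extension.

Suppose that $X$ is not uniruled. Then $a*\pt=0$ for every $a$ of positive degree, and so $D_X\pt=0$.

\begin{definition}\label{kappa}
The \emph{core} $\Core(X)$ of a non-uniruled manifold $X$ is the core datum over $\Bbbk_X$ with
$$L=\bigl(H^*(X)\otimes\Bbbk_X[[z]]\bigr)^{zD_X},\qquad D=D_X,\qquad p=\pt,\qquad \pi=\pt*,$$
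and with $\A$ the algebra of quantum multiplications by even classes on $L/zL$. The \emph{Kodaira dimension} of $X$ is
$$\kappa(X)=\max\{k\le n:\ p\in D^k(L[z^{-1}])\}.$$
If $X$ is uniruled, we put $\kappa(X)=-\infty$.
\end{definition}

The condition $p\in D^k(L[z^{-1}])$ depends only on the equivalence class of the core. Indeed, suppose that $D^kg=p$ has a solution over an extension $K'$ of $K$. Write $g$ in a basis of $L$ and apply a $K$-linear retraction $K'\to K$ to its coefficients. The result is a solution over $K$.

\subsection{Minimal manifolds}

\begin{prop}\label{minimal}
Let $X$ be minimal. Then $X$ is not uniruled, and
$$\kappa(X)=\max\{k: c_1(X)^k\ne0\}.$$
The equivalence class of $\Core(X)$ determines the Betti numbers of $X$ and the number $\int_Xc_1^n$. The algebra $\A$ is the whole even quantum cohomology algebra.
\end{prop}

\begin{proof}
In a nonzero genus zero invariant $\langle\pt,a_2,\dots,a_m\rangle_\beta$ with $\beta\ne0$, each $a_i$ has $|a_i|\ge1$. The dimension formula then gives $c_1(\beta)\ge2$. So $X$ is not uniruled.

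The coefficient of $Q^\beta t^{i_1}\cdots t^{i_m}$ in $a*b$ is a class $c$ with
$$|c|=|a|+|b|-c_1(\beta)+\sum_j(|\phi_{i_j}|-1),$$
and only classes with $c_1(\beta)\le0$ occur. Hence $E*$ raises $|\cdot|$ by at least one. The part that raises it by exactly one comes from $c_1*$ at $t=0$, in classes with $c_1(\beta)=0$. By the divisor axiom this part is $c_1\cup$.

In particular $E*$ is nilpotent, so $L=H^*(X)\otimes\Bbbk_X[[z]]$. This proves the assertion about $\A$. Moreover
$$(E*)^n=c_1^n\cup{}=\Bigl(\int_Xc_1^n\Bigr)\pi .$$
Since $-E*$ is the reduction of $zD$ modulo $z$ and $\pi\ne0$, the core determines $\int_Xc_1^n$.

Let $L'\subset L$ be the lattice spanned by the vectors $z^{\lceil n-|a|\rceil}a$, with $a$ running through a homogeneous basis. By (\ref{D}), $D$ preserves $L'$. It acts on $L'/zL'\cong H^*(X)\otimes\Bbbk_X$ as $-c_1\cup$ on the even part and as $\frac12-c_1\cup$ on the odd part.

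A formal connection has at most one stable lattice whose residue has its eigenvalues in $[0,1)$. So $L'$ is determined by $D$. The elementary divisors of $L'\subset L$, on the even and odd parts separately, give the Betti numbers.

It remains to compute $\kappa$, and for this we can restrict to the even part. There $D$ acts on $z^rL'/z^{r+1}L'$ as $r-c_1\cup$, which is invertible for $r\ne0$. If $D^kg=\pt$, it follows that $g\in L'$ and that $\pt\in c_1^k\cup H^*(X)$. Conversely, if $\pt\in c_1^k\cup H^*(X)$, we can solve $D^kg=\pt$ modulo $zL'$. We can then remove the error, because $D$ is bijective on $zL'$. By Poincar\'e duality, $\pt\in c_1^k\cup H^*(X)$ if and only if $c_1^k\neq0$.
\end{proof}

\section{Equivariant invariants of the blow-up cobordism}

\subsection{The cobordism}

Let $Z\subset X$ be a connected symplectic submanifold of real codimension at least four, and let $\tX$ be the blow-up of $X$ along $Z$. Let $W$ be a small equivariant symplectic blow-up of $X\times\PP^1$ along $Z\times\{0\}$, where $T=S^1$ rotates $\PP^1$.

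The action on $W$ is Hamiltonian and semifree. It has three fixed components $F$:
\begin{itemize}
\item the proper transform of $X\times\{0\}$, which is $\tX$ up to deformation;
\item a copy of $Z$ in the exceptional divisor;
\item the fiber $X=X\times\{\infty\}$.
\end{itemize}
Write $H_T^*(\pt)=\C[\lambda]$. The equivariant Chern roots of the normal bundle of $F$ are
$$x_j=\rho_j+w_j\lambda,\qquad w_j=\pm1.$$
We choose the sign so that $w=1$ along $\tX$. The moment map is a perfect Morse--Bott function with extrema $\tX$ and $X$. Hence $H^*(W)$ restricts onto $H^*(\tX)$ and onto $H^*(X)$.

Fix an invariant tame almost complex structure on $W$ that is a product away from a small neighborhood of the exceptional divisor. Choose a point $x\in X$ far from $Z$, and let
$$i:\Sigma=\{x\}\times\PP^1\hookrightarrow W$$
be the corresponding orbit sphere. Put $d_{\tX}=0$ and $d_X=[\Sigma]$, and let $d_Z$ be the class of an orbit sphere from $\tX$ to $Z$. These three classes have different areas.

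From now on $\{\phi_i\}$ denotes homogeneous equivariant lifts of a basis of $\bigoplus_{p\ge2}H^{2p}(W)$, and $\tau=\sum t^i\phi_i$. The series in $Q$ run over the monoid generated by the classes of pseudo-holomorphic spheres in $W$. Let $k$ be the fraction field of $\C((\lambda^{-1}))[\log\lambda]$, with $\log(-\lambda)=\log\lambda+\pi\sqrt{-1}$. We use the two domains
$$\Lambda=\C[\lambda][[t,Q]]\ \subset\ A=k[[t,Q]]$$
and their fraction fields $K_0\subset K_1$. All of them carry the derivation $\partial_\lambda$. Let $\sigma=e^{-z\partial_\lambda}$ be the substitution $\lambda\mapsto\lambda-z$. Tensor products with $H_T^*(W)$ are taken over $\C[\lambda]$.

\subsection{The fundamental solution and the shift operator}

The fundamental solution $M$ of $W$ is defined by
$$(Ma,b)=(a,b)+\sum_{(\beta,m)\ne(0,0)}\frac{Q^\beta}{m!}\Bigl\langle a,\tau,\dots,\tau,\frac{b}{z-\psi}\Bigr\rangle_{0,m+2,\beta}.$$
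By localization its coefficients are rational in $\lambda$ and $z$. We expand them at $z=0$, so that $M$ is an invertible operator over $k((z))[[t,Q]]$.

Let $\alpha$ be one of the $\phi_i$ or a class in $H^2_T(W)$, and define $\partial_\alpha$ as in section 2. Put $\alpha^\flat=0$ in the first case and $\alpha^\flat=\alpha$ in the second. The topological recursion relation and the divisor equation give
\begin{equation}\label{Mflat}
M\circ(z\partial_\alpha+\alpha*)=(z\partial_\alpha+\alpha^\flat\cup)\circ M.
\end{equation}

Let $\deg=\lambda\partial_\lambda+\mu$ be the degree operator on equivariant cohomology. Let $E_W=c_1^T(W)+\sum(1-|\phi_i|)t^i\phi_i$, and put
$$D_W=z\partial_z+\deg-z^{-1}E_W*.$$
The homogeneity of $M$ and (\ref{Mflat}) imply
\begin{equation}\label{MD}
M\circ D_W=(z\partial_z+\deg-z^{-1}c_1^T(W)\cup)\circ M.
\end{equation}
The same identities hold for the non-equivariant fundamental solution $M_F$ of a fixed component.

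The next statement is the theorem on shift operators of \cite{BMO}, \cite{I1}, which refines Seidel's construction \cite{Se}. We recall the proof, to make clear that it uses only localization.

\begin{prop}\label{shift}
There is an operator $\Sh$ on $H_T^*(W)\otimes\Lambda[[z]]$ with $\Sh(fv)=\sigma(f)\Sh v$ and
\begin{equation}\label{S}
(M\Sh v)|_F=Q^{d_F}\prod_{w_j=1}x_j\prod_{w_j=-1}(x_j+z)^{-1}\cdot\sigma\bigl((Mv)|_F\bigr).
\end{equation}
\end{prop}

\begin{proof}
Consider the Hamiltonian fibration $W\times_{S^1}S^3\to\PP^1$. It carries an action of a two-torus, whose second factor has parameter $z$ and rotates the base. The equivariant cohomology of each of the fibers over $0$ and $\infty$ is $H_T^*(W)[z]$. The two identifications differ by $\sigma$.

Define $\Sh$ by the invariants in section classes with one insertion supported on each of these two fibers and any number of insertions of the natural lift of $\tau$. The total space is closed, so these invariants are polynomials in $\lambda$ and $z$.

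A torus-fixed stable section consists of the section through a point of some $F$, together with trees in the two special fibers. In the localization formula the trees at the two ends sum to $M$ and to its adjoint. By unitarity of $M$, this expresses $M\Sh M^{-1}$ through the fixed sections alone. The class of such a section and the inverse Euler class of its moving deformations give the factor displayed in (\ref{S}).
\end{proof}

\subsection{Restriction to a fixed component}

Let $G$ be the Stirling series
$$\log G(x)=-\frac{x\log x-x}{z}-\frac12\log x-\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Bigl(\frac zx\Bigr)^{2m-1}.$$
It satisfies
\begin{equation}\label{Gamma}
G(x-z)=x\,G(x),\qquad (z\partial_z+x\partial_x)\log G(x)=-\frac xz-\frac12 .
\end{equation}
For a fixed component $F$ put
$$G_F=\prod_j\frac{G(x_j)}{G(w_j\lambda)}\ \in\ H^{\ev}(F)\otimes k((z)).$$
This is the exponential of a class of positive degree.

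We need to evaluate $M_F$ at an even class $\theta=\theta^0+\theta^2+\theta^{\ge4}$, where superscripts denote real degrees. As dictated by the string and divisor equations, $M_F(\theta)$ means $e^{(\theta^0+\theta^2)/z}M_F$ after the substitution
\begin{equation}\label{subst}
\textstyle\sum t^i\phi_i\mapsto\theta^{\ge4},\qquad Q^\beta\mapsto e^{\theta^2(\beta)}Q^\beta
\end{equation}
in the variables of $F$. Here we read $e^{m\log(\pm\lambda)}$ as $(\pm\lambda)^m$.

\begin{prop}\label{restriction}
For each fixed component $F$ there are a class $\tau_F\in H^{\ev}(F)\otimes A$ and an even $A[[z]]$-linear map
$$R_F:H_T^*(W)\otimes A[[z]]\to H^*(F)\otimes A[[z]]$$
such that
\begin{equation}\label{R}
G_F\cdot(Mv)|_F=M_F(\tau_F)R_Fv .
\end{equation}
Modulo $Q$ we have $\tau_F=\tau|_F+\gamma_F$, where $\gamma_F$ is the coefficient of $z^{-1}$ in $\log G_F$. The direct sum of the three maps $R_F$ is an isomorphism.
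\end{prop}

\begin{proof}
This is the standard consequence of localization and quantum Riemann--Roch used in \cite{Br}, \cite{FL}, \cite{I2}. For the moment let $\tau$ range over all of $H_T^*(W)$. Put $J=zM(1)$, so that the derivative of $J$ in the direction $v$ is $Mv$.

The fixed loci that contribute to $J|_F$ are of two kinds. In the first kind, the last marked point is at the end of a cover of an orbit sphere. Its cotangent line then has nonzero weight, so the sum $\epsilon(z)$ of these contributions is regular at $z=0$.

In the second kind, the last marked point lies on a component that is mapped into $F$. Take the maximal connected subcurve in $F$ that contains it, and cut at the nodes where the curve leaves this subcurve. These contributions add up to the invariants of $F$, twisted by the inverse equivariant Euler class of its normal bundle, with insertions $\tau|_F+\epsilon(-\psi)$.

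Thus $J|_F$, expanded at $z=0$ and after $z\mapsto-z$, is a point of Givental's Lagrangian cone for the twisted theory of $F$. The quantum Riemann--Roch theorem says that multiplication by $G_F$ carries this cone to the untwisted one. By \cite{Gi}, the tangent space at any point of the untwisted cone is, in our sign convention, $M_F(\tau_F)\bigl(H^*(F)\otimes A[[z]]\bigr)$ for a unique $\tau_F$. The vectors $G_F\cdot(Mv)|_F$ are tangent vectors, and (\ref{R}) follows.

Modulo $Q$, both $M$ and $M_F$ are exponentials of cup products. Then (\ref{R}) gives the stated value of $\tau_F$. It also shows that, modulo $Q$, the map $R_F$ is restriction to $F$ followed by multiplication by an invertible class. The last assertion now follows from the classical localization theorem.
\end{proof}

We use (\ref{subst}) with $\theta=\tau_F$ to regard the quantum product and the operator $D_F$ of $F$ as defined over $A$. Put
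$$\eta_F=\partial_\lambda(\tau_F-\tau_F^0),\qquad\nabla_F=\partial_\lambda+z^{-1}\eta_F*.$$
Modulo $(t,Q)$ the operator $\eta_F*$ is nilpotent. Hence the series $\exp(-z\nabla_F)$ converges in the $(z,t,Q)$-adic topology.

\begin{prop}\label{intertwine}
There are a unit $u_F\in A[[z]]$ and an element $a_F\in z^{-1}A[[z]]$ such that
\begin{align}
R_F\,\Sh&=Q^{d_F}u_F\exp(-z\nabla_F)\,R_F,\label{RS}\\
R_F\,D_W&=(D_F+\lambda\nabla_F+a_F)\,R_F.\label{RD}
\end{align}
The operators $D_F$ and $\nabla_F$ commute. Modulo $z$, the map $R_F$ carries the algebra of quantum multiplications by even classes of $W$ onto that of $F$.
\end{prop}

\begin{proof}
Write $M_F(\tau_F)=e^{\tau_F^0/z}M_F'$. The identities (\ref{Mflat}) and (\ref{MD}) for $F$ give
\begin{equation}\label{conj}
M_F'\nabla_F=\partial_\lambda M_F',\qquad M_F'D_F=(z\partial_z+\mu-z^{-1}c_1(F)-n_F)M_F',
\end{equation}
where $n_F$ is the complex dimension of $F$. In particular $[D_F,\nabla_F]=0$ and $\sigma M_F'=M_F'\exp(-z\nabla_F)$.

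By the first identity in (\ref{Gamma}), conjugation by $G_F$ turns the operator on the right of (\ref{S}) into
$$Q^{d_F}\prod_{w_j=1}\lambda\prod_{w_j=-1}(z-\lambda)^{-1}\cdot\sigma .$$
Conjugation by $e^{\tau^0_F/z}$ contributes the further unit $\exp((\sigma\tau_F^0-\tau_F^0)/z)$. Together with (\ref{R}) and (\ref{conj}), this proves (\ref{RS}).

By the second identity in (\ref{Gamma}), we have $(z\partial_z+\deg)\log G_F=-z^{-1}\sum\rho_j$. Also $c_1^T(W)|_F=c_1(F)+\sum x_j$. So conjugation by $G_F$ turns the operator on the right of (\ref{MD}), restricted to $F$, into
$$z\partial_z+\mu-z^{-1}c_1(F)+\lambda\partial_\lambda-z^{-1}\lambda\sum w_j .$$
Now (\ref{conj}) gives (\ref{RD}).

In the same way, (\ref{Mflat}) gives $R_F(z\partial_\alpha+\alpha*)=(z\partial_\alpha+\theta_\alpha*)R_F$, where $\theta_\alpha=\partial_\alpha\tau_F+\alpha^\flat|_F$. Modulo $Q$ we have $\theta_\alpha=\alpha|_F$. Hence these classes and the unit span $H^{\ev}(F)\otimes A$, which proves the last assertion.
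\end{proof}

\begin{lemma}\label{generic}
For $F=X$ and $F=\tX$, the homomorphism $\Lambda_F\to A$ given by (\ref{subst}) with $\theta=\tau_F$ is injective. It therefore extends to an embedding $\Bbbk_F\subset K_1$.
\end{lemma}

\begin{proof}
Since $H^*(W)\to H^*(F)$ is onto, distinct curve classes of $F$ remain distinct in $W$. For the same reason, the linear map $t\mapsto(\tau|_F)^{\ge4}$ is onto at $\lambda=0$, and hence it is onto over $k$.

Let $f=\sum f_\beta Q^\beta$ be a nonzero element of $\Lambda_F$, and take $\beta$ of least area with $f_\beta\neq0$. The coefficient of $Q^\beta$ in the image of $f$ is a unit times $f_\beta\bigl((\tau|_F+\gamma_F)^{\ge4}\bigr)$. This is a nonzero polynomial in $t$.
\end{proof}

\subsection{The generic orbit}

Assume from now on that $X$ is not uniruled. By Theorem \ref{HLRthm}, neither is $\tX$.

\begin{prop}\label{orbit}
Let $\gamma\in H_T^*(\Sigma)$. A genus zero equivariant descendent invariant of $W$ with an insertion $i_*\gamma$ vanishes unless its class is a multiple of $[\Sigma]$. In that case it equals the invariant of $\Sigma$ with the insertion $\gamma$ and the restrictions of the other insertions.
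\end{prop}

\begin{proof}
Let $F$ be $X$ or $\tX$. We first note that Theorem \ref{HLRthm} also holds for the twisted invariants of $F$. By quantum Riemann--Roch, a twisted invariant is a sum of products of ordinary descendent invariants, linked by diagonal classes; compare \cite[Proposition 4.1]{LR1}. A factor of degree zero with a point insertion passes that insertion on to its neighbors. So if the total class is nonzero, some factor of nonzero degree has a point insertion, and that factor vanishes.

Now apply localization on $W$. After inverting $\lambda$, the class $i_*\gamma$ is a combination of the two fixed points of $\Sigma$. So the vertex that carries this insertion lies over $X$ or $\tX$ and has a point insertion. The rest of the curve enters the integral at this vertex only through insertions at the nodes. By the previous paragraph, the contribution is zero unless the vertex has degree zero.

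A vertex of degree zero with this insertion sits at a fixed point of $\Sigma$. Near $\Sigma$ the manifold $W$ is a product, so all edges at this vertex are covers of $\Sigma$. The vertices at their other ends therefore acquire point insertions. Continuing along the tree, we find that only curves in $\Sigma$ contribute.

The normal bundle of $\Sigma$ is equivariantly trivial. It gives no obstructions in genus zero, and its constant sections are removed by the constraint $i_*\gamma$. What is left is the localization formula for $\Sigma$.
\end{proof}

Let $V=i_*H_T^*(\Sigma)$. This is a direct summand of $H_T^*(W)$ of rank two.

\begin{cor}\label{quadratic}
The following statements hold.
\begin{itemize}
\item[(i)] $\Sh$ preserves $V\otimes\Lambda[[z]]$. The characteristic polynomial $\chi$ of its reduction modulo $z$ on this submodule is irreducible over $K_0$.
\item[(ii)] $\bigoplus R_F$ maps $V\otimes A[[z]]$ onto the span of the point classes of $X$ and $\tX$.
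\item[(iii)] $R_F([\Sigma]*v)=\pt*R_Fv$ for $F=X$ and $F=\tX$.
\end{itemize}
\end{cor}

\begin{proof}
Proposition \ref{orbit} gives $Mi_*=i_*M_\Sigma$ and $i^*M=M_\Sigma i^*$. The class $i_*\gamma$ restricts to a multiple of $\pt$ on $X$ and on $\tX$, and to zero on $Z$. Since $\rho_j\cup\pt=0$, formula (\ref{S}) gives $\Sh i_*=i_*\Sh_\Sigma$, where $\Sh_\Sigma$ is the shift operator of $\PP^1$.

At $t=0$ and $z=0$, the operator $\Sh_\Sigma$ is quantum multiplication by the class $y$ of the fixed point $0$. This class satisfies $y^2-\lambda y=Q^{[\Sigma]}$. So the discriminant of $\chi$ is congruent to $\lambda^2+4Q^{[\Sigma]}$ modulo $t$.

Give $Q^\beta$ the weight $\omega(\beta)$, give $\lambda$ the weight $\omega(\Sigma)/2$, and give each $t^i$ the weight $2\omega(\Sigma)$. Every nonzero element of $\Lambda$ then has an initial form, which is a Laurent polynomial, and initial forms multiply. The initial form of the discriminant is $\lambda^2+4Q^{[\Sigma]}$. This is not the square of a rational function, because it has distinct roots as a polynomial in $\lambda$. Hence the discriminant is not a square in $K_0$, and (i) follows.

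For $F=X$ and $F=\tX$, Theorem \ref{HLRthm} gives $M_F(\tau_F)\pt=e^{\tau_F^0/z}\pt$. By (\ref{R}), the image in (ii) is contained in the span of the two point classes. Equality holds modulo $(z,t,Q)$, and hence it holds exactly.

Finally, Proposition \ref{orbit} gives $[\Sigma]*v=i_*i^*v$. Therefore
$$M([\Sigma]*v)=i_*M_\Sigma i^*v=i_*i^*Mv=[\Sigma]\cup Mv.$$
Likewise $M_F(\tau_F)(\pt*a)=\pt\cup M_F(\tau_F)a$. Since $[\Sigma]|_F=\pt$, assertion (iii) follows from (\ref{R}).
\end{proof}

\section{The proof of the main theorems}

\subsection{Invariance of the core}

\begin{theorem}\label{blowup}
If $X$ is not uniruled and $\tX$ is a symplectic blow-up of $X$, then $\Core(X)$ and $\Core(\tX)$ are equivalent.
\end{theorem}

\begin{proof}
We may assume that the center is connected and has real codimension at least four, since a blow-up along a divisor is a deformation. We will construct one core datum from $W$ and show that it is equivalent to both cores.

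\medskip\noindent{\bf Step 1: two embeddings of one field.}
Let $K=K_0[y]/(\chi)$. This is a field by Corollary \ref{quadratic}(i), and $\partial_\lambda$ extends to it uniquely. Put $H=H_T^*(W)\otimes K[[z]]$.

The reduction of $\Sh$ has two distinct eigenvalues on $V\otimes K$, and one of them is $y$. Solving order by order in $z$, we find a unique $\Sh$-stable line in $V\otimes K[[z]]$ that lifts the $y$-eigenline. Let $p$ be a generator of this line, and write $\Sh p=sp$ with $s\in K[[z]]$ a unit.

Let $F$ be $X$ or $\tX$. Since $F$ is not uniruled,
\begin{equation}\label{ptflat}
\nabla_F\,\pt=0,\qquad D_F\,\pt=0 .
\end{equation}
By (\ref{RS}) and Corollary \ref{quadratic}(ii), the point class of $F$ spans an $\Sh$-stable line in $V\otimes K_1[[z]]$. Its eigenvalue modulo $z$ is $y_F=Q^{d_F}u_F|_{z=0}$. So $y_X$ and $y_{\tX}$ are the two roots of $\chi$ in $K_1$. We obtain two embeddings over $K_0$,
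$$\iota_F:K\to K_1,\qquad y\mapsto y_F,$$
and both commute with $\partial_\lambda$.

Fix $F$, and extend scalars along $\iota_F$. By uniqueness of the stable line, $p$ lies in the summand belonging to $F$, and $R_Fp=f\cdot\pt$ for a unit $f\in K_1[[z]]$. Put
$$\Psi=f^{-1}R_F,\qquad N=H^*(F)\otimes K_1[[z]].$$

By (\ref{RD}) and (\ref{ptflat}), the vector $D_Wp$ is a multiple of $p$. This can be tested after extension of scalars, so $D_Wp=ap$ with $a\in z^{-1}K[[z]]$. Conjugation by $f$ changes the right sides of (\ref{RS}) and (\ref{RD}) only by scalars. These scalars are determined by evaluating on $p$. Thus
\begin{equation}\label{normalized}
\Psi\circ s^{-1}\Sh=\exp(-z\nabla_F)\circ\Psi,\qquad
\Psi\circ(D_W-a)=(D_F+\lambda\nabla_F)\circ\Psi .
\end{equation}

\medskip\noindent{\bf Step 2: the unipotent part of the shift operator.}
Using Lemma \ref{fitting}, put
$$H_1=H^{\,s^{-1}\Sh-1},\qquad N_1=N^{T},\quad\text{where } T=-z\nabla_F.$$
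On $H_1$ the series $\log(s^{-1}\Sh)$ converges $z$-adically. We claim that $\Psi$ identifies the extension of $H_1$ with $N_1$, and that it carries $\log(s^{-1}\Sh)$ to $T$.

First consider another fixed component $F'$. By (\ref{RS}), the reduction of $\Sh$ on its summand is $Q^{d_{F'}}U$, where $U$ is invertible over $A$. The classes $d_F$ and $d_{F'}$ have different areas. Looking at the term of least area, we see that $\det(Q^{d_{F'}}U-y_F)\ne0$. So the extension of $H_1$ lies in the summand belonging to $F$.

On that summand, let $\Sh'$ denote the operator $\exp(T)$ in (\ref{normalized}). It is defined over $A[[z]]$ by a $(z,t,Q)$-adically convergent series, and then extended $\sigma$-linearly to $N$. Modulo $z$ we have $\Sh'-1=T_0U'$, where $U'$ is invertible over $A$ and commutes with $T_0$. Hence $N^{\Sh'-1}$ and $N_1$ have the same rank.

Let $v\in N_1$ and $r\geq1$. Choose $b\in A\setminus\{0\}$ such that $bv$ has coefficients in $A$ modulo $z^r$. Since $bv\in N_1$, the series $\sum T^m(bv)/m!$ is a finite sum modulo $z^r$. So $\Sh'$ agrees on $bv$, modulo $z^r$, with the $z$-adic exponential of $T$. Both operators are $\sigma$-linear, so they agree on $v$ modulo $z^r$.

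It follows that $\Sh'$ is the $z$-adic exponential of $T$ on $N_1$. Therefore $N_1\subset N^{\Sh'-1}$, equality holds by rank, and $\log\Sh'=T$ there. This proves the claim.

\medskip\noindent{\bf Step 3: the core of $W$.}
On $H_1[z^{-1}]$ define
\begin{equation}\label{DW}
D=D_W-a+\frac{\lambda}{z}\log(s^{-1}\Sh).
\end{equation}
By (\ref{normalized}) and Step 2, the map $\Psi$ carries $D$ to
$$D_F+\lambda\nabla_F-\lambda\nabla_F=D_F .$$
Since $D_F$ commutes with $\nabla_F$, we have $[D_F,T]=T$. So $zD_F$ preserves $N_1$. It follows that $D$ maps $H_1$ to $z^{-1}H_1$ and satisfies $D(gv)=z(\partial_zg)v+gDv$. Also $Dp=0$. Put
$$L=(H_1)^{zD}.$$

The class $\eta_F$ is even and has no component of degree zero. By Lemma \ref{nilpotent}, the reduction of $N_1$ modulo $z$ contains the generalized kernel of $E*$. Lemma \ref{fitting} then gives $(N_1)^{zD_F}=N^{zD_F}$. By Lemma \ref{generic}, this module is the extension of the module of $\Core(F)$ from $\Bbbk_F$ to $K_1$.

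So $\Psi$ identifies the extension of $(L,D,p)$ with that of the first three entries of $\Core(F)$. By Proposition \ref{intertwine}, the quantum multiplications by even classes of $W$ preserve $L/zL$. They form an algebra $\A$, whose extension corresponds to the algebra of $\Core(F)$. By Corollary \ref{quadratic}(iii), the element $\pi=[\Sigma]*$ corresponds to $\pt*$.

We have shown that the core datum $(L,D,p,\A,\pi)$ over $K$ is equivalent to $\Core(F)$. This datum was defined in terms of $W$, $y$ and $p$ alone. The component $F$ entered only through the choice of the embedding $\iota_F$. Hence the datum is equivalent both to $\Core(X)$ and to $\Core(\tX)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (i) holds by Definition \ref{kappa}, and part (iii) is contained in Proposition \ref{minimal}.

For (ii), let $X$ and $X'$ be birational. By Theorem \ref{HLRthm}, either both are uniruled, or no manifold in the chain joining them is uniruled. In the first case both have $\kappa=-\infty$. In the second case, a deformation does not change the core, and a blow-up or blow-down does not change its equivalence class by Theorem \ref{blowup}. So $\Core(X)$ and $\Core(X')$ are equivalent, and $\kappa(X)=\kappa(X')$.
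\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Neither manifold is uniruled, so their cores are equivalent, as we have just seen. All three assertions now follow from Proposition \ref{minimal}.
\end{proof}

\section{Applications}

\subsection{Dimension four}

\begin{proof}[Proof of Corollary \ref{four}]
Both invariants are unchanged by blowing up, and both equal $-\infty$ exactly for blow-ups of rational and ruled manifolds; see \cite{Li}, \cite{LR1}. So we may assume that $X$ is neither rational nor ruled and contains no exceptional sphere. Let $K=-c_1(X)$.

We claim that $X$ is minimal in our sense. If not, there is a simple pseudo-holomorphic sphere in a class $B$ with $K\cdot B<0$. By the adjunction formula $B^2\ge-1$, and equality would make the sphere exceptional. So $B^2\ge0$.

If $b^+>1$, then $K$ is represented by a possibly empty pseudo-holomorphic curve \cite{Ta}, and positivity of intersections gives $K\cdot B\ge0$. If $b^+=1$, then $K^2\ge0$ and $K\cdot[\omega]\ge0$ by \cite{Liu}, and the light cone lemma gives $K\cdot B\ge0$. Either way we have a contradiction.

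By Theorem \ref{main1}(iii), $\kappa(X)$ is $0$ if $K$ is torsion, $1$ if $K$ is not torsion and $K^2=0$, and $2$ if $K^2\ne0$. These are the values of the Kodaira dimension in \cite{Li}.
\end{proof}

\subsection{Projective manifolds}

\begin{proof}[Proof of Corollary \ref{projective}]
Since $K_Y$ is nef, $Y$ has no curve with $c_1>0$, so it is minimal. By weak factorization, $X$ and $Y$ are birational as symplectic manifolds. Thus $\kappa(X)$ is the largest $k$ with $K_Y^k\ne0$. This is the numerical dimension of $K_Y$, and it is the Kodaira dimension when $K_Y$ is semiample.

Let $X'$ be a second such manifold, with smooth minimal model $Y'$, and suppose that $X$ and $X'$ are symplectically birational. Then so are $Y$ and $Y'$. By Theorems \ref{main1} and \ref{main2}, the classes $K_Y$ and $K_{Y'}$ have the same numerical dimension, and $K_Y^n=K_{Y'}^n$. The number $K_Y^n$ is the canonical volume of $X$. It is positive exactly when $X$ is of general type.
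\end{proof}

\begin{remark}
If the minimal model $Y$ is singular, the core of a resolution contains classes supported over the singular locus. To identify $\kappa$ with the numerical dimension of $K_Y$, one would have to show that these classes do not affect the divisibility of the point class. We do not know how to do this in general. Such a result, together with abundance, would give the symplectic invariance of the Kodaira dimension for all projective manifolds.
\end{remark}

\subsection{Non-K\"ahler manifolds}

Theorem \ref{main2} requires no complex structure. We record two special cases.

\begin{cor}
Birational closed symplectic manifolds with $c_1=0$ in rational cohomology have the same Betti numbers. A minimal manifold that is birational to one of them also has $c_1=0$ in rational cohomology.
\end{cor}

\begin{proof}
A manifold with $c_1=0$ is minimal and has $\kappa=0$. Apply Theorems \ref{main2} and \ref{main1}.
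\end{proof}

\begin{cor}
Suppose that $X$ and $X'$ are birational and that their genus zero invariants vanish in all nonzero classes, as happens when they are symplectically aspherical. Then $H^{\ev}(X;\C)$ and $H^{\ev}(X';\C)$ are isomorphic algebras.
\end{cor}

\begin{proof}
For these manifolds the quantum product is the cup product. By Theorem \ref{main2}, the two algebras become isomorphic over an extension of $\C$. Their isomorphisms form an algebraic variety over $\C$, which is therefore nonempty and has a complex point.
\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\bibitem[Ba]{Ba} V. Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers}, in New trends in algebraic geometry, Cambridge Univ. Press, 1999, 1--11.

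\bibitem[BMO]{BMO} A. Braverman, D. Maulik and A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011), 421--458.

\bibitem[Br]{Br} J. Brown, \emph{Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. 2014, 5437--5482.

\bibitem[Cai]{Cai} J. Cai, \emph{The quartic threefold is symplectically irrational}, arXiv:2605.29143.

\bibitem[CL]{CL} B. Chen and A.-M. Li, \emph{Symplectic virtual localization of Gromov--Witten invariants}, preprint, 2006.

\bibitem[Co]{Co} T. Coates, \emph{Riemann--Roch theorems in Gromov--Witten theory}, Ph.D. thesis, University of California, Berkeley, 2003.

\bibitem[CG]{CG} T. Coates and A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007), 15--53.

\bibitem[FL]{FL} H. Fan and Y.-P. Lee, \emph{On Gromov--Witten theory of projective bundles}, Michigan Math. J. 69 (2020), 153--178.

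\bibitem[Gi]{Gi} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in Frobenius manifolds, Aspects Math. E36, Vieweg, 2004, 91--112.

\bibitem[GS]{GS} V. Guillemin and S. Sternberg, \emph{Birational equivalence in the symplectic category}, Invent. Math. 97 (1989), 485--522.

\bibitem[Hi]{Hi} A. Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HS]{HS} A. Hirschi and M. Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, arXiv:2212.11797.

\bibitem[HLR]{HLR} J. Hu, T.-J. Li and Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008), 231--275.

\bibitem[I1]{I1} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017), 315--343.

\bibitem[I2]{I2} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

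\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Li]{Li} T.-J. Li, \emph{Symplectic 4-manifolds with Kodaira dimension zero}, J. Differential Geom. 74 (2006), 321--352.

\bibitem[LR1]{LR1} T.-J. Li and Y. Ruan, \emph{Uniruled symplectic divisors}, Commun. Math. Stat. 1 (2013), 163--212.

\bibitem[LR2]{LR2} T.-J. Li and Y. Ruan, \emph{Symplectic birational geometry}, in New perspectives and challenges in symplectic field theory, CRM Proc. Lecture Notes 49, Amer. Math. Soc., 2009, 307--326.

\bibitem[Liu]{Liu} A.-K. Liu, \emph{Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996), 569--585.

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997), 1046--1095.

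\bibitem[Ta]{Ta} C. H. Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem[Wa]{Wa} C.-L. Wang, \emph{On the topology of birational minimal models}, J. Differential Geom. 50 (1998), 129--146.

\bibitem[Wu]{Wu} J. Wu, \emph{On the symplectic deformation invariance of Kodaira dimension for threefolds}, arXiv:2611.37066.

\end{thebibliography}

\end{document}
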